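\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.} }{\hfill{\bf Q.E.D.}\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Regularity of multi--matrix models, their spectral curve\\ and the Tracy--Widom law}
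\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider several Hermitian or real symmetric random matrices coupled by a real analytic potential of arbitrary strength, assuming that the spectra stay in a compact part of the domain of analyticity. We prove that such a model is, up to a vanishing error in total variation, the sum of another model and of independent Gaussian matrices of macroscopic size. It follows that every limiting eigenvalue density is H\"older continuous with the optimal exponent $1/3$ and is real analytic wherever it is positive.

For uniformly convex potentials we show that each density lives on one interval with square--root edges, and that the largest eigenvalues of the different matrices have independent Tracy--Widom fluctuations. Without convexity we obtain the Airy spacings at every regular edge, provided the model has no outliers.
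\end{abstract}

\section{Introduction}
This paper concerns the eigenvalues of $R$ coupled random matrices of size $N$ with law
\begin{equation}\label{model}
\dd\PP_N=\frac1{\mathcal Z_N}\exp\Big(-N\sum_\alpha\Tr V_\alpha\big(P_\alpha(M_1,\dots,M_R)\big)\Big)\,\dd M_1\cdots\dd M_R .
\end{equation}
The sum is finite, the $P_\alpha$ are self--adjoint noncommutative polynomials and the $V_\alpha$ are real analytic. All polynomial potentials are of this form.

Our starting point is the work of Balogh and Bertola \cite{BB} on the Cauchy chain, whose terms are $V_j(M_j)$ and $\ln(M_j+M_{j+1})$. There the eigenvectors can be integrated out, which leaves a vector potential problem. They proved that its resolvents lie on a pseudo--algebraic curve and that its supports are finite unions of intervals, extending the one--matrix theorem of \cite{DKM}. Regularity of this kind is the first step towards the local statistics of the eigenvalues. That programme has been carried out for one matrix (see \cite{BEY} and its references) and for several models with an explicit eigenvalue density \cite{BGS,BeBo,DKMo}.

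A general interaction admits no known reduction to eigenvalues, and much less has been proved. For polynomial potentials the limit laws have finite free Fisher information \cite{Voi}, which gives $L^3$ densities for the single matrices and H\"older distribution functions for polynomials in them \cite{BaMa}. Under a convexity condition the supports are connected \cite{GS}. Figalli and Guionnet \cite{FG} proved local universality when the interaction is a sufficiently small perturbation of independent convex one--matrix models. To our knowledge, neither analyticity of the density nor edge universality was known for general interactions outside that perturbative regime. We obtain them as follows.

In Section \ref{sproblem} we state the standing assumption, which keeps the spectra away from infinity and from the singularities of the potential. We verify it for two large classes of models.

In Section \ref{sgauss} we prove the structural result of the paper, Theorem \ref{main}. There is a $t>0$, {\em independent of $N$}, such that up to a vanishing error in total variation
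\begin{equation}\label{decomp}
(M_1,\dots,M_R)=(X_1,\dots,X_R)+\sqrt t\,(G_1,\dots,G_R).
\end{equation}
Here the $G_j$ are GUE or GOE matrices, independent of each other and of $X$. Neither convexity nor weak coupling is required, and the model may be critical or have several phases.

In Section \ref{sconvex} we describe the spectrum of $X_j$ in the special case of a convex potential.

In Section \ref{scurve} we deduce from (\ref{decomp}) a spectral curve for the resolvent, and the regularity of all limiting densities (Theorem \ref{curve}). For convex potentials the density is $h(x)\sqrt{(x-a)(b-x)}$ with $h$ analytic and positive (Corollary \ref{onecut}).

In Section \ref{sedge} we prove the Tracy--Widom law for all convex models (Theorem \ref{TW}), and universality of the edge spacings for nonconvex models without outliers (Theorem \ref{gaps}). Section \ref{sex} contains examples.

\subsection{Connection to the heat equation}
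Adding Gaussian matrices runs the heat equation on the density (\ref{model}), so (\ref{decomp}) asks us to run it backwards. The use of a Gaussian component to prove universality is due to Johansson \cite{Joh}. An approximate backward flow was introduced for Wigner matrices in \cite{EPRSY}, entry by entry and for times that tend to zero with $N$. The forward flow was studied for critical one--matrix models in \cite{CKLW} and for convex multi--matrix potentials in \cite{Jek}.

We reach a fixed time by working with the logarithm of the density. On products of traces the Laplacian is a first order operator plus a small second order one \cite{Ceb,DHK}. We find norms in which the whole Laplacian loses only one derivative on products of degree at most $N^{2/3}$. The backward equation, truncated at that degree, can then be solved by the shrinking radius argument of the Cauchy--Kovalevskaya theorem \cite{Nis}.

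Once (\ref{decomp}) is available we rely on known results about a fixed matrix plus a Gaussian one \cite{Pas,Bia,AEKS}. The convex case also uses Caffarelli's contraction theorem \cite{Caf}, which was applied to log--gases in \cite{CL}.

\section{The multi--matrix problem}\label{sproblem}
Let $\HH_N$ be the space of real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices of size $N$. For $\beta=1$ the $P_\alpha$ have real coefficients. We write $\tr=\frac1N\Tr$, and $\|M\|=\max_j\|M_j\|$ for the operator norm of a tuple. Gradients, Laplacians and Brownian motions on $\HH_N^R$ refer to the scalar product
\begin{equation}\label{scalar}
\langle H,K\rangle=\frac\beta2N^2\sum_j\tr H_jK_j .
\end{equation}
The standard Gaussian vector $G$ for (\ref{scalar}) consists of independent GOE or GUE matrices with limiting spectrum $[-2,2]$. Constants $c,C>0$ never depend on $N$, which is assumed large.

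Each $V_\alpha$ is real analytic on an open set $J_\alpha\subset\R$. The measure (\ref{model}) lives on the set where $\spec P_\alpha(M)\subset J_\alpha$ for all $\alpha$, and has there the density $\mathcal Z_N^{-1}e^{-N^2\V}$, with
\[
\V(M)=\sum_\alpha\tr V_\alpha(P_\alpha(M)).
\]
We denote by $\Omega^\delta$ the open $\delta$--neighborhood of a set $\Omega$ in operator norm, and by $\partial_H$ the derivative in the direction $H$.

\begin{definition}
The model is {\bf admissible} if the following two conditions hold.
\begin{itemize}
\item[{\bf [A1]}] $0<\mathcal Z_N<\infty$.
\item[{\bf [A2]}] There are $L>0$ and compact sets $\Sigma_\alpha\subset J_\alpha$, independent of $N$, such that
\[
\Omega=\{M:\ \|M\|\le L,\ \spec P_\alpha(M)\subset\Sigma_\alpha\text{ for all }\alpha\}
\]
satisfies $\eps_N:=1-\PP_N(\Omega)\to0$.
\end{itemize}
It is {\bf convex} if in addition
\begin{itemize}
\item[{\bf [A3]}] $\Omega$ is convex and there are $c_0,\delta_0>0$, independent of $N$, such that on $\Omega^{\delta_0}$
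\begin{equation}\label{hess}
\partial_H^2\V\ge c_0\sum_j\tr H_j^2\qquad\text{for all }H\in\HH_N^R .
\end{equation}
\end{itemize}
\end{definition}

\begin{definition}
Fix $j$ and let $\mu_N$ be the empirical spectral measure of $M_j$. A probability measure $\mu$ is a {\bf limiting measure} of $M_j$ if $\limsup_N\PP_N(\mu_N\in\mathcal U)>0$ for every weak neighborhood $\mathcal U$ of $\mu$.
\end{definition}

\begin{remark}\rm
Condition [A2] plays the part of the growth conditions of \cite{BB}. For the Cauchy chain it says that the eigenvalues stay in a compact subset of $(0,\infty)$. We do not assume that the limiting measure is unique.
\end{remark}

Norm bounds of the following type are known (see \cite{GMS}, and \cite{GS,Jek} for convex potentials). We include a proof that covers both values of $\beta$.

\begin{proposition}\label{adm}
\begin{enumerate}
\item Let $\V=\tr\big(g\sum_jM_j^{2D}+Q(M)\big)$, with $g>0$ and $Q$ any self--adjoint polynomial of degree less than $2D$. Then the model is admissible.
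\item If all $J_\alpha=\R$ and (\ref{hess}) holds everywhere, then the model is admissible and convex.
\end{enumerate}
\end{proposition}
\begin{proof}
In both cases it suffices to show that $\PP_N(\|M\|>L)\to0$ for some $L$, since $\Omega$ can then be taken to be a ball.

1. Let $q\in\{N-1,N\}$ be even. For even $a\le q$ put $S_a=\sum_j\tr M_j^a$ and $u_a=\|S_a\|_{L^{q/a}(\PP_N)}$, with $u_0=R$. Suppose $a\ge2D$, and set $b=a-2D$, $p=q/a$ and $H_j=M_j^{b+1}$. Integration by parts gives
\[
\E\big[S_a^{p-1}\partial_H\V\big]=N^{-2}\,\E\big[S_a^{p-1}\operatorname{div}H+(p-1)S_a^{p-2}\partial_HS_a\big].
\]
By H\"older's inequality for traces and Young's inequality, $\partial_H\V\ge gS_a-CS_b$. Next, $\partial_HS_a=aS_{a+b}\le aNS_aS_b$ and $(p-1)a\le N$. Finally, by (\ref{magic}) below,
\[
N^{-2}\operatorname{div}H=\frac\beta2\sum_j\sum_{l=0}^b\Big(\tr M_j^l\,\tr M_j^{b-l}+\frac{2-\beta}N\tr M_j^b\Big)\le C\sum_{l\text{ even}}S_lS_{b-l},
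\]
where the terms with odd $l$ are bounded using $2|xy|\le x^2+y^2$. H\"older's inequality for $\PP_N$ now yields
\[
u_a\le C\sum_{l\text{ even},\ l\le b}u_lu_{b-l},
\]
with $C$ independent of $a$. In particular $u_{2D}\le C$, and then $u_a\le C$ for $a<2D$ by Jensen's inequality. Since $\sum_l(1+l)^{-2}(1+b-l)^{-2}\le C(1+b)^{-2}$, induction gives $u_a\le RL_0^a(1+a)^{-2}$ for a large constant $L_0$. Hence $\PP_N(\|M\|\ge2L_0)\le N(2L_0)^{-q}\,\E S_q\le RN2^{-q}$.

2. The minimizer $M^\circ$ of $\V$ is unique, hence invariant under conjugation. It is therefore a tuple of scalars independent of $N$. Integration by parts against the field $M-M^\circ$ gives $c_0\,\E\sum_j\tr(M_j-M_j^\circ)^2\le R$. So the scalar matrices $\E M_j$ are bounded. By Gaussian concentration for uniformly log--concave measures, a unit vector $e$ satisfies $|e^*(M_j-\E M_j)e|>x$ with probability at most $2e^{-cNx^2}$. A union bound over a $\frac14$--net of the sphere, with at most $9^{2N}$ points, finishes the proof.
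\end{proof}

\section{Existence of the Gaussian component}\label{sgauss}

\begin{theorem}\label{main}
For every admissible model there is $t_0>0$ with the following property. For $0<t\le t_0$ there are random tuples $X\in\HH_N^R$, independent of $G$, with conjugation invariant law and $\|X\|\le L+1$, such that
\[
d_{\rm TV}\big(\PP_N,\ \text{law of }X+\sqrt t\,G\big)\le C\big(\eps_N+e^{-cN^{2/3}}\big).
\]
\end{theorem}

Put $\Gamma(U,U')=N^2\langle\nabla U,\nabla U'\rangle$, extended bilinearly to complex functions. The function $p_s=e^{-N^2U_s}$ solves the backward heat equation $\partial_sp_s=-\frac12\Delta p_s$ exactly when
\begin{equation}\label{HJ}
\mathcal E_s:=\partial_sU_s-\tfrac12\big(\Gamma(U_s,U_s)-\Delta U_s\big)
\end{equation}
vanishes. We first construct $U_s$ with $U_0$ close to $\V$ and $\mathcal E_s$ very small.

\subsection{Trace polynomials}
Fix $\delta\in(0,\frac14)$ so small that on $\Omega^{4\delta}$ the spectrum of each $P_\alpha$ lies in a compact set $\Sigma_\alpha'\subset J_\alpha$ independent of $N$. In the convex case we also take $4\delta\le\delta_0$.

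Surround each $\Sigma'_\alpha$ by a contour for the Cauchy formula of $V_\alpha$, and let $\eta>0$ bound from below the distances of the contours from these sets. Cut the contours into finitely many arcs of diameter at most $\eta/32$. Pick a point $\zeta$ on each arc and put $Y=\eta(\zeta-P_\alpha)^{-1}$. For $z$ on that arc,
\[
(z-P_\alpha)^{-1}=\eta^{-1}\sum_{l\ge0}\Big(\frac{\zeta-z}\eta\Big)^lY^{l+1}.
\]
Cauchy's formula therefore gives, on $\Omega^{4\delta}$,
\begin{equation}\label{series}
\V=\sum_Y\sum_{l\ge1}c_{Y,l}\tr Y^l,\qquad |c_{Y,l}|\le C\,32^{-l}.
\end{equation}

We call {\em letters} the finitely many functions $Y$, their adjoints, and the $M_j/(L+1)$. They have norm at most one on $\Omega^{4\delta}$. For $\beta=1$ they are symmetric matrices, so the transpose of a word in the letters is the reversed word.

Since $\partial_HY=\eta^{-1}Y(\partial_HP_\alpha)Y$, the derivative of any letter is a fixed finite linear combination of terms $uH_jv$, where $u,v$ are words. Consequently, for a word $w$ of length $|w|=k$,
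\begin{equation}\label{cyc}
\partial_H\tr w=\sum_j\tr(H_j\,D_jw),
\end{equation}
where $D_jw$ is a combination of words of length $k+O(1)$ whose coefficients have absolute sum at most $Ck$.

If $E$ runs over an orthonormal basis of $\HH_N$ and $\kappa=2-\beta$, then for every complex matrix $A$
\begin{equation}\label{magic}
\sum_EEAE=(\tr A)I+\frac\kappa NA^{\mathsf T},\qquad N^2\sum_E\tr(AE)\,E=A+\kappa A^{\mathsf T}.
\end{equation}

A {\em monomial} is a formal commutative product $m=\tr w_1\cdots\tr w_d$, of degree $|m|=\sum|w_i|$; the trace of the empty word is $1$. A {\em trace polynomial} is a formal complex linear combination $U=\sum c_mm$. It defines a function on $\Omega^{4\delta}$, where every monomial has modulus at most one. The Leibniz rule and (\ref{magic}) express $\Delta m$ and $\Gamma(m,m')$ as trace polynomials. We fix these expressions, cutting each cyclic word at an arbitrary place, and extend them linearly and bilinearly.

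For $8\le r\le16$ put $\omega_k=r^k/(1+k)^2$ and $\omega(m)=\prod_i\omega_{|w_i|}$, and define
\[
\|U\|_{r,q}=\sum_m|c_m|\,(1+|m|)^q\,\omega(m).
\]
The norm $\|\cdot\|_{r,0}$ is submultiplicative. The weights satisfy
\begin{equation}\label{weights}
2\le\frac{\omega_{k+1}}{\omega_k}\le16,\qquad
\sum_{l=0}^k\omega_l\omega_{k-l}\le C\omega_k,\qquad
\omega_{k+l}\le(1+\min(k,l))^2\omega_k\omega_l .
\end{equation}
In particular $\omega(m)\ge2^{|m|}$. The factor $(1+k)^{-2}$ is there for the middle inequality, which saves one derivative in the next lemma. From now on $n=\lfloor N^{2/3}\rfloor$.

\begin{lemma}\label{tame}
There is $C_0$ such that for all $r\in[8,16]$ and all $U$ of degree at most $n$,
\[
\|\Gamma(U,U)-\Delta U\|_{r,3}\le C_0\big(1+\|U\|_{r,3}\big)\|U\|_{r,4}.
\]
\end{lemma}
\begin{proof}
Let $|w|=k$ and $|w'|=l$. By (\ref{cyc}) and (\ref{magic}),
\[
\Gamma(\tr w,\tr w')=\sum_j\tr\Big(D_jw\,\big(D_jw'+\kappa(D_jw')^{\mathsf T}\big)\Big).
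\]
Its norm $\|\cdot\|_{r,0}$ is at most $Ckl\,\omega_{k+l}\le Ckl(1+\min(k,l))^2\omega_k\omega_l$. By the Leibniz rule, for $|m'|\le|m|$,
\[
\|\Gamma(m,m')\|_{r,0}\le C|m|(1+|m'|)^3\omega(m)\omega(m'),
\]
and the same holds for $\Gamma(m',m)$. All the terms have degree at most $2|m|+C$. Summing over $m,m'$ gives $\|\Gamma(U,U)\|_{r,3}\le C\|U\|_{r,4}\|U\|_{r,3}$.

In $\Delta\tr w$ the two derivatives fall on letters in positions $i\le i'$. For each value $l$ of $i'-i$ there are at most $k$ such pairs. Each pair produces a bounded number of terms $\sum_E\tr(EuEv)$, with bounded coefficients, where $|u|=l+O(1)$ and $|v|=k-l+O(1)$. By (\ref{magic}) such a term equals $\tr u\,\tr v+\frac\kappa N\tr(u^{\mathsf T}v)$. Hence (\ref{weights}) gives
\[
\|\Delta\tr w\|_{r,0}\le Ck\sum_{l=0}^k\Big(\omega_l\omega_{k-l}+\frac{\omega_k}N\Big)\le C\Big(k+\frac{k^2}N\Big)\omega_k .
\]
The Laplacian of a monomial also contains the cross terms $N^{-2}\Gamma(\tr w_i,\tr w_{i'})$, multiplied by the remaining factors. Altogether
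\[
\|\Delta m\|_{r,0}\le C\Big(|m|+\frac{|m|^2}N+\frac{|m|^4}{N^2}\Big)\omega(m)\le C|m|\,\omega(m)\qquad\text{for }|m|\le n .
\]
The terms have degree at most $|m|+C$, so $\|\Delta U\|_{r,3}\le C\|U\|_{r,4}$.
\end{proof}

\subsection{The backward flow}
\begin{lemma}\label{flow}
There are $t_1>0$, independent of $N$, and trace polynomials $U_s=\sum c_m(s)m$, smooth in $s\in[0,t_1]$ and real valued on $\Omega^{4\delta}$, such that
\begin{equation}\label{coef}
\sum_m\big(|c_m(s)|+|\dot c_m(s)|\big)2^{|m|}\le C .
\end{equation}
With $\xi_s=N^2\nabla U_s$, the following estimates hold on $\Omega^{4\delta}$:
\begin{gather}
|U_0-\V|+|\mathcal E_s|\le C2^{-n},\label{err}\\
\|\xi_s\|+\|\partial_s\xi_s\|\le C,\qquad\|\partial_H\xi_s\|\le C\|H\|,\label{drift}\\
|\partial_H^2(U_s-\V)|\le C(s+2^{-n})\sum_j\tr H_j^2 .\label{hess2}
\end{gather}
\end{lemma}
\begin{proof}
Let $\Pi U$ be obtained by deleting the monomials of degree greater than $n$ and then averaging with the formal conjugate, in which the coefficients are conjugated and each $\tr w$ is replaced by $\tr w^*$. The map $\Pi$ increases none of the norms. As a function, $\Pi U$ is the real part of the truncation of $U$. Using the series (\ref{series}), consider the finite dimensional differential equation
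\[
\dot U_s=\tfrac12\,\Pi\big(\Gamma(U_s,U_s)-\Delta U_s\big),\qquad U_0=\Pi\V .
\]
The number $B=16\|\V\|_{16,3}$ is finite and independent of $N$. Set
\[
\Lambda=C_0(B+2),\qquad r(s)=16e^{-\Lambda s},\qquad\phi(s)=r(s)\|U_s\|_{r(s),3},
\]
and define $t_1$ by $r(t_1)=9$. The function $\phi$ is locally Lipschitz and $\phi(0)\le B$. Since $\frac{\dd}{\dd s}r^{1+|m|}=-\Lambda(1+|m|)r^{1+|m|}$, Lemma \ref{tame} gives, for almost every $s\le t_1$ in the interval of existence,
\[
\phi'\le r\,\big(C_0(1+\phi)-\Lambda\big)\,\|U_s\|_{r,4}.
\]
The right side is nonpositive as long as $\phi\le B+1$. Thus $\phi\le B$, and the solution exists on all of $[0,t_1]$.

It follows that $\|U_s\|_{8,4}\le C\|U_s\|_{9,3}\le C$. A second use of Lemma \ref{tame} gives $\|\Gamma(U_s,U_s)-\Delta U_s\|_{8,3}\le C$, and (\ref{coef}) follows.

The function $\Gamma(U_s,U_s)-\Delta U_s$ is real. So $-2\mathcal E_s$ is the real part of the sum of its terms of degree greater than $n$, which is at most $C2^{-n}$ in modulus. Together with (\ref{series}) this proves (\ref{err}).

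Finally, (\ref{cyc}), (\ref{magic}) and the Cauchy--Schwarz inequality give for each monomial
\[
\|N^2\nabla m\|\le C|m|,\qquad\|\partial_HN^2\nabla m\|\le C|m|^2\|H\|,\qquad|\partial_H^2m|\le C|m|^2\sum_j\tr H_j^2 .
\]
Summing with the help of (\ref{coef}) and (\ref{series}) we get (\ref{drift}) and (\ref{hess2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $t_0\le t_1$ with $Ct_0+6\sqrt{t_0}<\delta$, where $C$ is the constant in (\ref{drift}). We compare two measures on the continuous paths $(Z_s)_{0\le s\le t}$ in $\HH_N^R$.

Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $\Omega^{3\delta}$ and supported in $\Omega^{4\delta}$. The first measure is the law $\mathsf P$ of the diffusion
\[
\dd Z_s=-(\chi\xi_s)(Z_s)\,\dd s+\dd B_s,\qquad Z_0\sim\PP_N .
\]
Let $\mathsf W$ be the $\sigma$--finite law of Brownian motion started from Lebesgue measure. The second measure is
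\[
\dd\mathsf Q=\mathcal Z_N^{-1}e^{-N^2U_t(Z_t)}\,\mathbf 1_{\Omega^\delta}(Z_t)\,\dd\mathsf W ,
\]
whose total mass we call $q_N$. The measure $\mathsf W$ is invariant under time reversal. Hence, under $\mathsf Q/q_N$, the endpoint $X:=Z_t$ has the density
\begin{equation}\label{lawX}
(q_N\mathcal Z_N)^{-1}e^{-N^2U_t}\,\mathbf 1_{\Omega^\delta},
\end{equation}
and $Z_{t-s}-Z_t$ is a Brownian motion independent of $X$. In particular $Z_0=X+\sqrt t\,G$. The density (\ref{lawX}) is conjugation invariant and $\|X\|\le L+1$. It remains to show that $\mathsf P$ and $\mathsf Q/q_N$ are close.

Consider the event
\[
\mathcal G=\Big\{Z_t\in\Omega^\delta,\ \sup_{s\le t}\|Z_s-Z_t\|<\delta\Big\}.
\]
L\'evy's maximal inequality and the usual norm bound for Gaussian matrices show that $\sup_{s\le t}\|B_s\|\le3\sqrt t$ except with probability $Ce^{-cN}$. By (\ref{drift}) and the choice of $t_0$,
\begin{equation}\label{good}
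\mathsf P(\mathcal G)\ge1-\eps_N-Ce^{-cN},\qquad\mathsf Q(\mathcal G)\ge q_N(1-Ce^{-cN}).
\end{equation}
The paths in $\mathcal G$ stay in $\Omega^{2\delta}$. On $\mathcal G$, Girsanov's theorem therefore gives
\[
\frac{\dd\mathsf P}{\dd\mathsf W}=\frac{e^{-N^2\V(Z_0)}}{\mathcal Z_N}\exp\Big(-\int_0^t\langle\xi_s,\dd Z_s\rangle-\frac{N^2}2\int_0^t\Gamma(U_s,U_s)\,\dd s\Big).
\]
It\^o's formula, stopped at the exit from $\Omega^{3\delta}$, gives on the same event
\[
\int_0^t\langle\xi_s,\dd Z_s\rangle=N^2\Big(U_t(Z_t)-U_0(Z_0)-\int_0^t\big(\partial_sU_s+\tfrac12\Delta U_s\big)\dd s\Big).
\]
Combining the two with (\ref{HJ}) and (\ref{err}), we find on $\mathcal G$
\[
\frac{\dd\mathsf P}{\dd\mathsf Q}=\exp\Big(N^2(U_0-\V)(Z_0)+N^2\int_0^t\mathcal E_s(Z_s)\,\dd s\Big)=1+O(N^22^{-n}).
\]
With (\ref{good}) this shows first that
\begin{equation}\label{mass}
q_N=1+O\big(\eps_N+e^{-cN^{2/3}}\big),
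\end{equation}
and then that $d_{\rm TV}(\mathsf P,\mathsf Q/q_N)=O(\eps_N+e^{-cN^{2/3}})$. Comparing the two laws of $Z_0$ proves the theorem.
\end{proof}

In the rest of the paper $t$ is fixed, $X$ has the law (\ref{lawX}), and $\nu_N$ is the empirical spectral measure of $X_j$. In statements about convergence in law or in probability we may take $M=X+\sqrt t\,G$.

\section{The special case of convex potentials}\label{sconvex}
Assume [A3]. By (\ref{hess2}) we can take $t$ so small that $U_t$ satisfies (\ref{hess}), with $c_0/2$ in place of $c_0$, on the convex set $\Omega^\delta$. We always do so for convex models. We need the following result.

\begin{theorem}[Caffarelli \cite{Caf}]\label{caff}
Let $e^{-f}$ be a probability density on a Euclidean space such that $f-c|x|^2/2$ is convex, the value $+\infty$ being allowed. The unique gradient of a convex function that carries the standard Gaussian measure to $e^{-f}\dd x$ is Lipschitz with constant $c^{-1/2}$.
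\end{theorem}

\begin{proposition}\label{Xconvex}
For a convex model the following statements hold.
\begin{enumerate}
\item If $f:\HH_N\to\R$ satisfies $|f(A)-f(A')|^2\le\tr(A-A')^2$, then $\operatorname{Var}f(X_j)\le CN^{-2}$. In particular $\nu_N-\E\nu_N\to0$ weakly in probability.
\item Suppose that $\E\nu_N\to\nu$ along a subsequence. Then $\supp\nu$ is connected, and
\begin{equation}\label{diverge}
\int\frac{\dd\nu(y)}{(u-y)^2}=\infty\qquad\text{for every }u\in\supp\nu .
\end{equation}
Along this subsequence, any neighborhood of $\supp\nu$ contains $\spec X_j$ with probability tending to one.
\end{enumerate}
\end{proposition}
\begin{proof}
The density (\ref{lawX}) is $e^{-c\langle X_j,X_j\rangle/2}$ times a log--concave function of $X$. Marginals of log--concave functions are log--concave (Pr\'ekopa's theorem), so Theorem \ref{caff} applies to the law of $X_j$. Thus $X_j$ has the law of $T(G')$, where $G'$ is a standard Gaussian matrix and $T$ is $C$--Lipschitz for (\ref{scalar}). The Gaussian Poincar\'e inequality gives the variance bound. Applying it to $f(A)=\tr\varphi(A)$ with $\varphi$ Lipschitz completes the first statement.

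By uniqueness, $T$ commutes with conjugations. Let $A=\operatorname{diag}(g_1,\dots,g_N)$. Then $T(A)$ commutes with all diagonal sign matrices, so $T(A)=\operatorname{diag}(x_1,\dots,x_N)$. The Lipschitz bound, applied to $A$ and its conjugate by the transposition of $i$ and $i'$, reads
\[
|x_i-x_{i'}|\le C|g_i-g_{i'}| .
\]
Hence $T(G')=h_N(G')$ for a random $C$--Lipschitz function $h_N:\R\to[-L-1,L+1]$.

Any subsequence of the given one has a further subsequence along which, almost surely, $\nu_N\to\nu$, $\|G'\|\to2$, and the spectral measure of $G'$ tends to the semicircle law $\sigma$ on $[-2,2]$. The functions $h_N$ are precompact for locally uniform convergence. Each limit $h$ is $C$--Lipschitz and carries $\sigma$ to $\nu$. So $\supp\nu=h([-2,2])$ is connected, and all the eigenvalues of $h_N(G')$ approach this set. Finally, for $u=h(x)$ with $|x|\le2$, the integral (\ref{diverge}) is at least $C^{-2}\int(x-y)^{-2}\dd\sigma(y)=\infty$.
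\end{proof}

\section{Spectral curve}\label{scurve}
We return to an arbitrary admissible model. For a compactly supported probability measure $\nu$ put
\[
W_\nu(w)=\int\frac{\dd\nu(y)}{w-y},\qquad\Phi_\nu(w)=w+tW_\nu(w),\qquad\theta(u)=t\int\frac{\dd\nu(y)}{(u-y)^2}\quad(u\in\R).
\]
Let $v(u)=0$ if $\theta(u)\le1$. Otherwise let $v(u)$ be the positive solution of $t\int|u+iv-y|^{-2}\dd\nu(y)=1$. We write $\nu\boxplus\sigma_t$ for the free convolution of $\nu$ with the semicircle law of variance $t$.

\begin{theorem}[Pastur \cite{Pas}, Biane \cite{Bia}]\label{biane}
Let $A_N\in\HH_N$ be deterministic, with bounded norms and with spectral measures tending to $\nu$. Then the spectral measure of $A_N+\sqrt t\,G_1$ tends in probability to $\mu=\nu\boxplus\sigma_t$. The function $v$ is continuous, and $\Phi_\nu$ extends to a homeomorphism of $\{u+iy:\ y\ge v(u)\}$ onto the closed upper half plane. Its inverse is $w(z)=z-tW_\mu(z)$, and $\mu$ has the continuous density $\rho(x)=\im w(x)/(\pi t)$.
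\end{theorem}

A point $b$ is a {\em regular right edge} of a density $\rho$ if, near $b$, we have $\rho(x)=h(x)\sqrt{(b-x)_+}$ with $h$ analytic and $h(b)>0$. Regular left edges are defined symmetrically. A point $b$ is a {\em cusp} if $\rho(x)\sim c|x-b|^{1/3}$ on both sides of it.

\begin{theorem}\label{curve}
Let $\mu$ be a limiting measure of $M_j$ in an admissible model. Then $\mu=\nu\boxplus\sigma_t$ for a compactly supported probability measure $\nu$. Consequently:
\begin{enumerate}
\item The measure $\mu$ has a density $\rho$ such that $\rho^3$ is Lipschitz on $\R$, and $\rho$ is real analytic on $\{\rho>0\}$.
\item For $\im z>0$ the point $(z,W_\mu(z))$ lies on the curve
\begin{equation}\label{spcurve}
z=w+tW_\nu(w),\qquad W=W_\nu(w),\qquad w\in\C\setminus\supp\nu .
\end{equation}
Let $\mathcal S=\{x\in\R:\ w(x)\in\supp\nu\}$, a compact set on which $\rho$ vanishes. Near each point of $\R\setminus\mathcal S$, the function $W_\mu$ on the upper half plane solves a monic equation of degree at most three with analytic coefficients.
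\item Each zero of $\rho$ in $\supp\mu\setminus\mathcal S$ is a regular edge or a cusp. If $\mathcal S$ is empty, then $\supp\mu$ is a finite union of compact intervals.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
The new assertion is that $\mu$ has a semicircular component. The consequences follow by Biane's analysis \cite{Bia}, which we repeat in the form needed here.
\end{remark}

\begin{proof}[Proof of Theorem \ref{curve}]
The probability measures on $[-L-1,L+1]$ form a compact set. On this set the map $\nu\mapsto\nu\boxplus\sigma_t$ is continuous, and it is injective because $W_\nu(z-tW_\mu(z))=W_\mu(z)$. It is thus a homeomorphism onto a compact image. By compactness the convergence in Theorem \ref{biane} is uniform over $\|A_N\|\le L+1$. Conditioning on $X$ in Theorem \ref{main}, we get
\begin{equation}\label{close}
\mu_N-\nu_N\boxplus\sigma_t\to0\qquad\text{weakly in probability.}
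\end{equation}
Every limiting measure therefore belongs to the image. Formula (\ref{spcurve}) follows from Theorem \ref{biane}.

Write $\Phi=\Phi_\nu$. Suppose $\rho(x)>0$ and let $w=w(x)=u+iv$. Since $t\int|w-y|^{-2}\dd\nu=1$, Jensen's inequality gives
\[
\re\Phi'(w)=1-t\int\frac{(u-y)^2-v^2}{|w-y|^4}\,\dd\nu(y)=2tv^2\int\frac{\dd\nu(y)}{|w-y|^4}\ge\frac{2v^2}t .
\]
So $w(z)$ continues analytically across $x$, and $|w'(x)|\le t/(2v^2)$. Hence $\rho$ is analytic at $x$ and $|(\rho^3)'(x)|\le3/(2\pi^3t^2)$. As $\rho$ is continuous, the first statement follows. At such a point the equation in the second statement has degree one.

Suppose now that $\rho(x)=0$ and $x\notin\mathcal S$. Then $u=w(x)$ is real and $\Phi$ is real analytic near $u$, with $\Phi'=1-\theta$ and $\Phi'''=-\theta''<0$. Thus $\Phi-x$ vanishes at $u$ to order at most three. The Weierstrass preparation theorem, applied to $\Phi(z-tW)-z$, completes the second statement. There are three cases.
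\begin{itemize}
\item If $\theta(u)<1$, then $v$ vanishes near $u$ and $x\notin\supp\mu$.
\item If $\theta(u)=1$ and $\theta'(u)\neq0$, then $v>0$ on exactly one side of $u$. The local inverse of $\Phi$ is a real power series in $\sqrt{\pm(z-x)}$ with nonzero linear term. Taking imaginary parts shows that $x$ is a regular edge.
\item If $\theta(u)=1$ and $\theta'(u)=0$, then $v>0$ on both sides of $u$. For real $x'\ne x$ near $x$, the number $w(x')$ is the nonreal root in the upper half plane of $x'-x=-c(w-u)^3+O((w-u)^4)$. So $x$ is a cusp.
\end{itemize}
Edges and cusps are isolated among the zeros of $\rho$ in $\supp\mu$. If $\mathcal S$ is empty, this compact set of zeros is therefore finite, and it contains the boundary of $\supp\mu$.
\end{proof}

\begin{corollary}\label{onecut}
In a convex model, every limiting measure of $M_j$ is supported on a single interval $[a,b]$. Its density is $h(x)\sqrt{(x-a)(b-x)}$, with $h$ analytic and positive on a neighborhood of $[a,b]$ in $\R$.
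\end{corollary}
\begin{proof}
By (\ref{close}) and the first part of Proposition \ref{Xconvex}, the limiting measures are the $\nu\boxplus\sigma_t$ with $\nu$ an accumulation point of $\E\nu_N$. By the second part, $\theta=\infty$ on the connected set $\supp\nu$. On each of the two complementary half lines, $\theta$ goes from $\infty$ to $0$ with nonvanishing derivative. Hence $\{\theta>1\}$ is an interval $(u_-,u_+)$ that contains $\supp\nu$, and $\theta'(u_\pm)\ne0$. So $\rho$ is positive and analytic between $a=\Phi_\nu(u_-)$ and $b=\Phi_\nu(u_+)$, vanishes elsewhere, and has regular edges at both points.
\end{proof}

\section{Universality at the edge}\label{sedge}
Let $g_1\ge g_2\ge\cdots$ be the eigenvalues of $G_1$. We denote by $(\mathfrak a_1,\mathfrak a_2,\dots)$ the limit in law of $(N^{2/3}(g_i-2))_{i\ge1}$. This is the Airy$_\beta$ point process, and $\mathfrak a_1$ has the Tracy--Widom distribution. We use the following known result.

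\begin{theorem}[\cite{AEKS}; see also \cite{CP,LS}]\label{deformed}
Let $A_N\in\HH_N$ be deterministic, with bounded norms and with spectral measures $\nu_{A_N}\to\nu$. Let $u\in\R$ stay at distance at least $\eta>0$ from $\spec A_N$, and suppose $\Phi_\nu'(u)=0<\Phi_\nu''(u)$. Let $u_N\to u$ be the nearby critical point of $\Phi_{\nu_{A_N}}$, and set
\[
b=\Phi_\nu(u),\qquad b(A_N)=\Phi_{\nu_{A_N}}(u_N),\qquad\gamma=\Big(\frac2{t^2\Phi_\nu''(u)}\Big)^{1/3}.
\]
For $\eps>0$ small enough in terms of $\nu,t,u,\eta$, let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $A_N+\sqrt t\,G_1$ below $b+\eps$. Then for each $k$
\[
\big(\gamma N^{2/3}(\lambda_i-b(A_N))\big)_{i\le k}\longrightarrow(\mathfrak a_i)_{i\le k}\qquad\text{in law.}
\]
If $u$ lies to the right of $\spec A_N$, then with probability tending to one there is no eigenvalue above $b+\eps$.
\end{theorem}

This is the Gaussian case of the band rigidity and edge universality theorems of \cite{AEKS}. In their language the solution of the Dyson equation is $(A_N-w_N(z))^{-1}$, where $w_N$ inverts $\Phi_{\nu_{A_N}}$. It is bounded near $b$, and $b(A_N)$ is a square--root edge followed by a gap of length bounded below. The constant $\gamma$ is determined by $\rho(x)\sim\pi^{-1}\gamma^{3/2}\sqrt{b-x}$.

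\begin{theorem}\label{TW}
Consider a convex model, and let $\lambda_{j,1}\ge\lambda_{j,2}\ge\cdots$ be the eigenvalues of $M_j$. There are deterministic numbers $b_{j,N}$ and $\gamma_{j,N}$, with $|b_{j,N}|\le C$ and $c\le\gamma_{j,N}\le C$, such that for each $k$ the vectors
\[
\big(\gamma_{j,N}N^{2/3}(\lambda_{j,i}-b_{j,N})\big)_{i\le k},\qquad j=1,\dots,R,
\]
converge jointly in law to $R$ independent copies of $(\mathfrak a_i)_{i\le k}$. Along any subsequence on which the spectral measure of $M_j$ converges, $b_{j,N}$ tends to the right edge $b$ of the limit and $\gamma_{j,N}$ tends to the constant $\gamma$ of that edge.
\end{theorem}
\begin{proof}
We first work along a subsequence on which $\E\nu_N$ converges for every $j$. Fix $j$, call the limit $\nu$, and let $u=u_+$ be as in the proof of Corollary \ref{onecut}. Then $\Phi_\nu'(u)=0<\Phi_\nu''(u)$ and $3\eta:=u-\max\supp\nu>0$.

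By Proposition \ref{Xconvex}, after a further extraction we have almost surely $\nu_N\to\nu$ and eventually $\spec X_j\subset(-\infty,u-2\eta]$. We can thus apply Theorem \ref{deformed} conditionally on $X$. Given $X$, the matrices $X_j+\sqrt t\,G_j$ are independent. This proves the joint convergence with the random centerings $b(X_j)$.

To remove the randomness put $\varphi(x)=1/\max(x,\eta)$ and
\[
f(A)=\min_{u-\eta\le w\le u+\eta}\big(w+t\tr\varphi(w-A)\big).
\]
The function $\Phi_{\nu_N}$ is convex to the right of $\spec X_j$, so $f(X_j)=b(X_j)$ with probability tending to one. The Hoffman--Wielandt inequality gives $|f(A)-f(A')|^2\le C\tr(A-A')^2$. By Proposition \ref{Xconvex}, the standard deviation of $f(X_j)$ is $O(N^{-1})=o(N^{-2/3})$. We may therefore center at $\E f(X_j)$, which tends to $b$.

Now define $b_{j,N}$ and $\gamma_{j,N}$ for all $N$ by requiring that $\gamma_{j,N}N^{2/3}(\lambda_{j,1}-b_{j,N})$ have the same first and third quartiles as $\mathfrak a_1$. The distribution function of $\mathfrak a_1$ is continuous and strictly increasing. Along a subsequence as above we thus have $\gamma_{j,N}\to\gamma$ and $b_{j,N}-\E f(X_j)=o(N^{-2/3})$. Every subsequence contains one of this kind, and all the assertions follow.
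\end{proof}

Without convexity a single stray eigenvalue of $X_j$ could sit at the point $u$, and this is known to change the edge statistics \cite{Pec}. A macroscopic hypothesis on the original model rules it out.

\begin{definition}
A model {\bf has no outliers} if for every self--adjoint polynomial $P$ and every $\eps>0$ there is $c>0$ such that, with probability tending to one, each eigenvalue of $P(M)$ has at least $cN$ eigenvalues of $P(M)$ within distance $\eps$.
\end{definition}

This holds whenever $M$ converges strongly in probability, that is, whenever the traces and the norms of all polynomials converge to those in a $C^*$--algebra with a faithful trace.

\begin{theorem}\label{gaps}
Consider an admissible model without outliers. Suppose that, along some sequence of sizes, the spectral measure of $M_j$ converges in probability to a measure $\mu$ with a regular right edge $b$, where $\rho(x)\sim\pi^{-1}\gamma^{3/2}\sqrt{b-x}$. For small $\eps>0$ let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $M_j$ below $b+\eps$. Then for each $k$, along that sequence,
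\[
\big(\gamma N^{2/3}(\lambda_1-\lambda_i)\big)_{i\le k}\longrightarrow(\mathfrak a_1-\mathfrak a_i)_{i\le k}\qquad\text{in law.}
\]
\end{theorem}
\begin{proof}
By (\ref{close}) and the homeomorphism noted before it, $\nu_N\to\nu$ in probability, where $\mu=\nu\boxplus\sigma_t$.

{\em Step 1: the critical point.} Near $b$ we have $W_\mu(z)=A(z)-\pi h(z)\zeta$, where $\zeta=\sqrt{z-b}$ and $A,h$ are real analytic. Hence
\[
w(z)=u+\pi th(b)\zeta+O(\zeta^2),\qquad u=b-tA(b),
\]
is an invertible real power series in $\zeta$. The identity $W_\nu(w(z))=W_\mu(z)$ holds for $\zeta$ in the first quadrant. It shows that $W_\nu$ continues analytically from the upper half plane to a disc about $u$, with real values on the real axis. So $u\notin\supp\nu$. From $\Phi_\nu(w)=b+\zeta^2$ we get $\Phi_\nu'(u)=0$ and $\Phi_\nu''(u)=2/(t^2\gamma^3)$.

{\em Step 2: $X$ as a function of $M$.} Here we use a transport map, in the spirit of \cite{FG}. For $M\in\Omega$ solve $\dot Z_s=-\frac12\xi_s(Z_s)$ with $Z_0=M$, and put $F(M)=Z_t$. By (\ref{drift}) the path stays in $\Omega^\delta$. If $\mathcal J_s$ is the Jacobian of the flow, Liouville's formula gives
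\[
\frac{\dd}{\dd s}\big(\ln\mathcal J_s-N^2U_s(Z_s)\big)=-N^2\Big(\tfrac12\Delta U_s+\partial_sU_s-\tfrac12\Gamma(U_s,U_s)\Big)=-N^2\mathcal E_s .
\]
By (\ref{err}), the injective map $F$ carries $\PP_N|_\Omega$ to a measure with density $(1+o(1))\mathcal Z_N^{-1}e^{-N^2U_t}$ on $F(\Omega)\subset\Omega^\delta$. This measure has mass $1-\eps_N$. By (\ref{lawX}) and (\ref{mass}), its distance in total variation from the law of $X$ tends to zero.

{\em Step 3: polynomial approximation.} Fix $\eta>0$ with $5\eta<\operatorname{dist}(u,\supp\nu)$. We claim that there is a finite set $\mathcal P$ of self--adjoint polynomials such that, for all $N$ and all $M\in\Omega$, some $P\in\mathcal P$ satisfies $\|F(M)_j-P(M)\|\le\eta$.

Given $\eta'>0$, truncate $\xi_s$ at a fixed degree, using (\ref{coef}). Replace each resolvent letter by a polynomial in $P_\alpha$, using uniform approximation on $\Sigma'_\alpha$. Then take the self--adjoint part, and for $\beta=1$ the real part. This approximates $\xi_s$ within $\eta'$ on $\Omega^{4\delta}$ by a polynomial of bounded degree. Its scalar coefficients depend on $s$, $N$ and the point, but they are uniformly bounded.

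By (\ref{drift}), the Euler scheme with $q$ steps for this approximate field computes $F(M)$ with error $O(q^{-1}+\eta')$ in operator norm, uniformly in $N$ and $M$. Its output is again a polynomial in $M$ of bounded degree with bounded coefficients. Taking $q$ large and $\eta'$ small, and rounding the coefficients, proves the claim.

{\em Step 4: conclusion.} Apply the absence of outliers to the finitely many $P\in\mathcal P$. By Weyl's inequality and Step 2, with probability tending to one each eigenvalue of $X_j$ has at least $cN$ eigenvalues within $3\eta$. An eigenvalue within $\eta$ of $u$ would then force $\nu_N([u-4\eta,u+4\eta])\ge c$, whereas this mass tends to zero in probability. So $\operatorname{dist}(u,\spec X_j)\ge\eta$ with probability tending to one. Theorem \ref{deformed} now applies conditionally on $X$, along almost surely convergent subsequences. The centering $b(X_j)$ cancels in the differences $\lambda_1-\lambda_i$.
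\end{proof}

\section{Two explicit examples}\label{sex}
Consider first
\[
\V=\tr\Big(\frac12\sum_jM_j^2+\sum_{i<j}g_{ij}(M_i-M_j)^4+g\Big(\sum_jM_j^2\Big)^2\Big),\qquad g,\,g_{ij}\ge0 .
\]
Each quartic term is a multiple of the fourth power of a Schatten norm of a linear function of $M$; for the last one, stack the $M_j$ in a column. So (\ref{hess}) holds everywhere with $c_0=1$. By Proposition \ref{adm}, Corollary \ref{onecut} and Theorem \ref{TW} apply for every interaction graph and all values of the couplings.

The second example shows that the exponent $1/3$ in Theorem \ref{curve} cannot be improved, in contrast with the exponent $1/2$ in \cite{BB,DKM}. It belongs to the family studied in \cite{DG}. Take $\beta=2$ and
\[
\V=\tr\Big(\frac14M_2^4-\frac54M_2^2+\frac14(M_1-M_2)^2\Big).
\]
Here $M_2$ is a quartic one--matrix model and $M_1=M_2+\sqrt2\,G_1$, so the model is admissible. The limiting measure $\nu$ of $M_2$ is the classical two--cut law, with density $\frac{|y|}{2\pi}\sqrt{(4-(y^2-\frac52)^2)_+}$. Under $\nu$ the variable $y^2-\frac52$ is semicircular, which gives $\int y^{-2}\dd\nu=\frac12$. With $t=2$ we get $\theta(0)=1$, and $\theta'(0)=0$ by symmetry. The limiting density of $M_1$ thus has a cusp at the origin.

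\section{Concluding remarks}
Several questions are not settled here.

We do not describe the density near the set $\mathcal S$ beyond its H\"older continuity. This set is empty for convex models but not in general: the double zero in the critical quartic one--matrix model belongs to it. For the Cauchy chain the number of intervals is finite even at critical points \cite{BB}. We do not know whether this is true of every admissible model.

The centering in Theorem \ref{TW} is deterministic but depends on $N$. To replace it by the limiting edge, when the limit is unique as in \cite{GS,Jek}, one needs a rate $o(N^{-2/3})$ for the convergence of expected analytic linear statistics of $X_j$. We have not proved such a rate.

For nonconvex models the absence of outliers is a hypothesis of Theorem \ref{gaps}, and it would be useful to derive it from conditions on the potential.

Finally, [A2] excludes hard edges, such as the contact point of the Cauchy chain studied in \cite{BeBo}. The densities are unbounded there, so no decomposition of the form (\ref{decomp}) can hold.

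\end{document}
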